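\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb,hyperref}
\theoremstyle{plain}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lmm}[thrm]{Lemma}
\newtheorem{prpstn}[thrm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Mod}[1]{\ (\mathrm{mod}\ #1)}
\newcommand{\la}{\lessapprox}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bz}{\mathbf{z}}
\begin{document}
\title{Primes with restricted digits in every base $q\ge5$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove the expected asymptotic formula for primes whose base $q$ digits avoid a given set, for every $q\ge5$ and every set of at most $q/5$ digits. In particular, infinitely many primes omit any given digit in base $5$, and infinitely many omit any two given decimal digits. If $q$ is a prime power, it suffices to allow $q^{7/8}$ digits, two of them consecutive.
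\end{abstract}
\maketitle

\section{Introduction}
Let $\mathcal D$ be obtained from $\{0,\dots,q-1\}$ by removing $s$ digits, of which $s'$ are coprime to $q$, and let
\[\mathcal A_k=\Bigl\{\sum_{0\le i<k}n_iq^i:\ n_i\in\mathcal D\Bigr\}.\]
If $\mathcal D$ contains two consecutive integers, then only the last digit should affect the chance that an element of $\mathcal A_k$ is prime. This predicts that $\Lambda$ has mean value about
\[\kappa=\frac{q(\phi(q)-s')}{(q-s)\phi(q)}\]
on $\mathcal A_k$. The prediction is hard to confirm because the density of $\mathcal A_k$ is a negative power of $q^k$, and this power gets worse as the base gets smaller.

Following work of Dartyge and Mauduit \cite{DM} on almost primes, Maynard \cite{May1} confirmed it for $s=1$ and $q>2\,000\,000$. In \cite{May2} he found the order of magnitude of the number of primes missing one decimal digit. He also stated there that his method gives the asymptotic formula for $s=1$ and $q\ge12$, and for $s\le q^{1/4-\epsilon}$ when $q$ is large; for $s\le q^{23/80}$ and large $q$ he obtained the order of magnitude. Karwatowski \cite{Kar} obtained the order of magnitude for $s=1$ and all $q\ge10$, and later for $q=9$ when the missing digit is $0$ or $8$ (see \cite[Remark 1.3]{Huang}). We lower the base to $5$, and allow a positive proportion of the digits to be removed arbitrarily.

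\begin{thrm}\label{thrm:Main}
Let $q\ge5$ and $s\le q/5$. Then
\[\sum_{n\in\mathcal A_k}\Lambda(n)=\kappa(q-s)^k+O_q\Bigl((q-s)^k\exp(-k^{1/5})\Bigr).\]
\end{thrm}

We have $\kappa>0$ whenever $s=1$, and also when $q=10$ and $s=2$. We know of no earlier proof in the literature that there are infinitely many primes missing a digit in base $5$ or $6$, or missing two decimal digits. The proof needs no machine computation. For prime power bases it also applies to much smaller sets of digits.

\begin{thrm}\label{thrm:Sparse}
The conclusion of Theorem \ref{thrm:Main} holds if $q$ is a prime power, $\#\mathcal D\ge q^{7/8}$, and $\mathcal D$ contains two consecutive integers.
\end{thrm}

No other structure is required of $\mathcal D$ here. When $q$ is large and $\mathcal D=\{s,\dots,q-1\}$, the smaller exponent $3/4+\epsilon$ is given in \cite{May2}.

One expects the formula with $s=1$ to hold for $q=3$ and $q=4$ as well. We do not prove this. The obstruction is described at the end of Section \ref{sec:Outline}.

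\section{Notation}
We write $e(x)=e^{2\pi ix}$, $\|x\|$ for the distance from $x$ to $\Z$, $n\sim N$ for $N\le n<2N$, and $\hat w(\theta)=\sum_vw(v)e(v\theta)$. Throughout $X=q^k$ is large, and
\[\#\mathcal D=q^{\alpha},\qquad \delta=1-\alpha.\]
The two theorems are proved together, in the following cases.
\begin{itemize}
\item \emph{Case I}: $q$ is a prime power. Then $\delta\le0.1387$, and we put $\nu=7/50$.
\item \emph{Case II}: $q$ is not a prime power, so $s\le q/5$. Then $\delta\le0.102$, and we put $\nu=4/25$.
\end{itemize}
We fix $\eta>0$ sufficiently small in terms of $q$. Implied constants may depend on $q$ and $\eta$, but exponents written $O(1)$, and positive constants written $c$, depend only on $q$. By $U\la V$ we mean $U\ll_\epsilon X^\epsilon V$ for all $\epsilon>0$. All parameters are at most $X^{O(1)}$. Errors smaller than every power of $X$ are called negligible, and are omitted.

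Let $Y$ be a power of $q$. A \emph{weight of length $Y$} is a function $w(\sum v_jq^j)=\prod_jw_j(v_j)$ of the digits of the integers in $[0,Y)$, where $\sum_v|w_j(v)|\le1$ and $|w_j|\le q^{-\alpha}$. If $u$ has length $Y$ we put $(u\otimes w)(a+Yb)=u(a)w(b)$. The factors in such a decomposition of a weight are its \emph{blocks}. The Fourier transform of a weight factors correspondingly, and each factor is bounded by $1$.

Let $\mathcal P$ be the set of weights in which each $w_j$ is the uniform probability on $\mathcal D$ or on $\{0,\dots,q-1\}$, the choice changing at most four times as $j$ increases. Thus $\#\mathcal P\la1$. Let $F_Y$ be the pointwise maximum of the members of $\mathcal P$ of length $Y$. Then
\begin{equation}\label{eq:F}
F_Y\le Y^{-\alpha},\qquad \sum_vF_Y(v)\la1,\qquad F_{YZ}\le F_Y\otimes F_Z.
\end{equation}

\section{Outline}\label{sec:Outline}
We compare the uniform measure $f$ on $\mathcal A_k$ with a model $f^\sharp$, which remembers only the first and last few digits and the distribution of $f$ to small moduli. Primes weighted by $f^\sharp$ can be counted using zeros of $L$-functions, much as in Bourgain's work \cite{Bou}. By Heath-Brown's identity, the comparison reduces to linear sums, sums of the divisor function, and bilinear sums with one variable of size $N\in[X^\nu,X^{1/3}]$. The same division is used by Fouvry, Kowalski and Michel \cite{FKM} for trace functions.

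The bilinear sums are the main difficulty. Unlike \cite{May1,May2}, we do not treat them through the $L^1$ norm of $\hat f$. As in the work of Mauduit and Rivat \cite{MR} we apply Cauchy's inequality twice. The first application leaves us to count points of $\mathcal A_k\times\mathcal A_k$ on a line $\Z\bn$, where $\bn=(n_1,n_2)$ has size $N$. We cut the digits into a middle block and two end blocks of length $Y$, with $Y$ a little larger than $N^{3/2}$. The equation of the line then splits into three equations, linked by two carries of size $O(N)$. The second application separates the ends, and we must show that each end distributes its carry evenly in mean square.

All vectors $\bn$ whose slope is within $1/Y$ of a given $\tau$ see the same leading digits, namely the \emph{slice} of pairs $(v_1,v_2)$ with $v_2=\tau v_1+O(1)$. This is typically a set of density $Y^{-2\delta}$ in a lattice parallelogram. There are about $N^2/Y$ such $\bn$, and the operators which average along them are almost orthogonal away from rational frequencies of small denominator. Those frequencies are controlled by the two-dimensional large sieve on small parts of the slice. The last digits behave in the same way, with a $q$-adic slope. These estimates hold for each $\tau$ separately, which lets us pay for the middle block, and for unusually heavy slices, with a moment bound in $\tau$.

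The divisor sums are treated by Linnik's dispersion method and Motohashi's formula for the additive divisor problem.

Diagonal terms confine our bilinear argument to $X^\delta<N<X^{1/2-\delta}$ at best. For $q=4$ this range says nothing about products of three or five primes of equal size, and for $q=3$ it is empty.

\section{Fourier analysis}
We begin with some estimates of a familiar kind (compare \cite[Section 5]{May1}), and then define the model. Put $\delta_4=0.07\delta$ if $s\le q/5$, and $\delta_4=\delta$ otherwise.

\begin{lmm}[Large sieve estimate]\label{lmm:LS}
Let $w$ be a weight of length $Y$, and let the points $\theta_i$ be $1/Z$-separated modulo $1$. Then $\sum_i|\hat w(\theta_i)|^2\ll(Y+Z)Y^{-\alpha}$. If $w\in\mathcal P$ and $Z\ll Y$ then $\sum_i|\hat w(\theta_i)|^4\ll Y^{\delta_4}$.
\end{lmm}
\begin{proof}
Apply the large sieve to $w$ and to $w*w$. We have $\sum|w|^2\le Y^{-\alpha}$. Revealing the digits in $v_1+v_2=v_3+v_4$ from the last one upwards, and detecting each resulting congruence modulo $q$ by characters, gives
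\[Y\sum|w*w|^2\le\prod_j\sum_{a\bmod q}|\hat w_j(a/q)|^4.\]
A factor equals $1$ if $w_j$ is uniform on all digits. Otherwise put $x=s/(q-s)$, so that $q^\delta=1+x$. Then $\sum_{a\ne0}|\hat w_j(a/q)|^2=x$ and $|\hat w_j(a/q)|\le\min(1,x)$ for $a\neq0$, so the factor is at most $1+\min(x,x^3)$. Finally $1+x^3\le(1+x)^{0.07}$ for $0\le x\le1/4$.
\end{proof}

Let $\mathcal R(D)$ be the set of fractions modulo $1$ whose denominator is at most $D$ and coprime to $q$.

\begin{lmm}[Rational frequencies]\label{lmm:Rational}
Let $w$ be the weight of length $Y$ with every digit uniform on $\mathcal D$, let $D\ge2$, and put $\Sigma=\sum_{0\ne\rho\in\mathcal R(D)}|\hat w(\rho)|$.
\begin{enumerate}
\item We have $\Sigma\ll D^{2\delta}+D^2Y^{-\alpha/2}$.
\item If $Y\ge D^5$ then $\Sigma\ll D^{2\delta}\exp(-c\log Y/\log D)$.
\item If $\log Y/\log D$ is large enough in terms of $q$ and $\epsilon$, then $\Sigma\ll D^\epsilon$.
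\end{enumerate}
\end{lmm}
\begin{proof}
Multiplication by $q$ permutes $\mathcal R(D)$. Part (1) follows from Cauchy's inequality and Lemma \ref{lmm:LS}, applied to two blocks of length $\asymp\min(D^2,Y^{1/2})$.

Since $\mathcal D$ has two consecutive elements, $|\hat w_j(\theta)|\le\exp(-c\|\theta\|^2)$. Among any $O(\log D)$ consecutive $j$ there is one with $\|q^j\rho\|\ge1/2q$. Using this on the digits outside the two blocks gives (2).

For (3), take $J$ blocks $u$ of length $q^b\asymp D^2$. By H\"older's inequality $\Sigma\le\sum_\rho|\hat u(\rho)|^J$. Each string $t_1\dots t_b$ begins the base $q$ expansion of $O(1)$ of the $\rho$, and $t_j\ne t_{j+1}$ implies $\|q^{j-1}\rho\|\ge q^{-2}$. Hence $\Sigma\ll(1+qe^{-cJ})^b$, and we take $J$ large.
\end{proof}

Let $f(n)=X^{-\alpha}$ if $n\in\mathcal A_k$, $n\ge X/q$ and $(n,q)=1$, and $f(n)=0$ otherwise. This is a weight. Put
\[Q=q^{\lfloor\eta k\rfloor},\qquad D_0=X^{\eta^2},\qquad\mathcal R=\mathcal R(D_0),\qquad A=D_0^{10^{-8}}.\]
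Let $w$ be a block of $f$ of length $Y\ge X^{1/5}$, possibly $f$ itself. Write $w=w_-\otimes w_0\otimes w_+$ with lengths $Q$, $Y_0=Y/Q^2$ and $Q$, and define
\[w^\sharp=w_-\otimes w_0^\flat\otimes w_+,\qquad w_0^\flat(v)=\frac1{Y_0}\sum_{\rho\in\mathcal R}\hat w_0(\rho)e(-\rho v)\quad(0\le v<Y_0).\]
Thus $w^\sharp$ is a linear combination of weights, all bounded in modulus by one member of $\mathcal P$. By Lemma \ref{lmm:Rational}(3) the moduli of the coefficients have sum $O(A)$. Summing geometric series gives
\begin{equation}\label{eq:Flat}
\widehat{w_0^\flat}(a/\ell)=\mathbf 1_{a/\ell\in\mathcal R}\,\hat w_0(a/\ell)+O(\ell D_0^3/Y_0).
\end{equation}
For $w=f$ we write $n=n_-+Qn_0+(X/Q)n_+$ accordingly, and let $\mathcal I$ be the set of intervals in $[X/q,X)$ obtained by fixing $n_+$.

\section{Slices}
We work at two \emph{places}. At the real place a \emph{slope} is a number $\tau\in[1/2,5/2)$, a \emph{level} $g$ is a power of $q$, and the \emph{classes} of level $g$ are the $2g$ equal intervals partitioning the slopes. At the $q$-adic place a slope is a unit of $\varprojlim\Z/q^j\Z$, a level is any $g\mid q^\infty$, and the classes are the reduced residue classes modulo $g$. We write $\E$ for the uniform average over $\tau$. The \emph{outer} digits of a string are the leading ones at the real place, and the last ones at the $q$-adic place.

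A \emph{slice} of length $Z=q^j$ is the set of $\bv\in([0,Z)\cap\Z)^2$ with
\[|v_2-\tau v_1-x|\le1\quad\text{(real)},\qquad v_2-\tau v_1\equiv x\Mod Z\quad\text{($q$-adic)},\]
for some $x$. Let $\fs_Y(\tau)$ be the largest value of $Z\sum_{\bv}F_Z(v_1)F_Z(v_2)$ over all slices of length $Z\le Y$. The outer digits of points in a slice lie in $O(1)$ shorter slices, and once they are fixed the remaining digits lie in a slice. So by \eqref{eq:F}
\begin{equation}\label{eq:Sub}
1\le\fs_Y\la Y^\delta,\qquad\fs_{YZ}\ll\fs_Y\fs_Z .
\end{equation}
If $Y$ is a power of $q$, then $\fs_Y$ varies by a bounded factor on each class of level $Y$.

The \emph{size} of a lattice in a normed plane is the area of the unit ball divided by four times the covolume. If the size is $W$, then independent lattice vectors have $|\bz||\bz'|\gg1/W$. The ball of radius $r$ contains $O(1+r^2W)$ primitive vectors, and $O(1+r/\lambda+r^2W)$ vectors in all, where $\lambda$ is the first minimum. For each slope and level we have a lattice $L_g$ of size $g$:
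\begin{align*}
L_g&=\Z^2,&|\bz|_g&=\max(|z_1|/g,\ |z_2-\tau z_1|)&&\text{(real)},\\
L_g&=\{\bz:z_2\equiv\tau z_1\Mod g\},&|\bz|_g&=\max(|z_1|,|z_2|)/g&&\text{($q$-adic)}.
\end{align*}
Let $m_g(\tau)\in[1,\sqrt g]$ be least such that the first minimum is at least $1/(m_g\sqrt g)$ throughout the class of $\tau$ of level $g$. Put $\fm_Y=\max_{g\mid Y}m_g$. Given $g$ and $\tau$, choose $t$ minimal with $(g,q^t)\ge m_g\sqrt g$, and write
\begin{equation}\label{eq:TW}
T=(g,q^t)\asymp m_g\sqrt g,\qquad W=g/T.
\end{equation}

Fix a smooth $\psi$ supported on $1/q\le|\xi|\le q$ with $\sum_{j\in\Z}\psi(\xi/q^j)=1$ for $\xi\ne0$. For weights $w_1,w_2$ of length $Y$ and a level $g\mid Y$ with $g>1$, define $\Delta_g(\tau)$ at the two places respectively as
\begin{gather*}
\sup_x\Bigl|\int\psi(\xi/g)\hat w_1(-\tau\xi/Y)\hat w_2(\xi/Y)e(x\xi)\,d\xi\Bigr|,\\
\sup_{x\in\Z}\Bigl|\sum_{a\bmod g,\ (a,g)=1}\hat w_1(-\tau a/g)\hat w_2(a/g)e(xa/g)\Bigr|.
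\end{gather*}
The average over $\tau$ in the next lemma is Kaufman's $L^2$ argument for projections \cite{Kau}. The outer digits are used to make it uniform in $x$. Deeper results on slices are due to Shmerkin \cite{Shm} and Wu \cite{Wu}, but we need explicit moments in $\tau$.

\begin{lmm}\label{lmm:Delta}
Given a collection of $\la1$ weights, there are functions $E_W(\tau)\ge0$, constant on classes of level $W$ and with $\E E_W\la W^{2\delta-1}$, such that every pair from the collection satisfies
\[\Delta_g^2\la\Omega_g:=T^{3\delta}E_W,\]
with $T,W$ as in \eqref{eq:TW}. Moreover
\begin{equation}\label{eq:Omega}
\E[\mathbf 1_{m_g\sim m}]\la m^{-2},\qquad\E[\mathbf 1_{m_g\sim m}\Omega_g]\la m^{\delta-1}g^{(5\delta-1)/2}.
\end{equation}
For the collection $\mathcal P$ we also have $E_W\la W^{\delta_4}$.
\end{lmm}
\begin{proof}
Let $w_i'$ be the block formed by the $t$ outer digits of $w_i$. Let $u_i$ be the adjacent block whose length is the largest power of $q$ not exceeding $W$. Define $E_W$ by taking
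\[\sup_{\text{class}}\int_{W/q\le|\xi|\le qW}|\hat u_1(-\tau\xi/W)\hat u_2(\xi/W)|^2d\xi\quad\text{or}\quad\sum_{\substack{a\bmod W\\(a,W)=1}}|\hat u_1(-\tau a/W)\hat u_2(a/W)|^2,\]
and summing over the $\la1$ possible pairs $u_1,u_2$. By Lemma \ref{lmm:LS}, the factor involving $\tau$ has mean square $O(W^{\delta-1})$, and the other factor then contributes $O(W^\delta)$. The pointwise bound follows from Cauchy's inequality and the same lemma.

In $\Delta_g$, expand the Fourier transforms of $w_1',w_2'$ as a sum over $\bv$, and let $B$ be the product of the cutoff and the transforms of the remaining digits. The square of $|B|$ has integral, or sum, $O(TE_W)$. By the choice of $T$, there are $O(T^2/g)$ vectors of $L_g$ with $|\bz|_g\le T/g$.

At the real place the Fourier transform of $B$ is negligible outside $[-X^\epsilon/T,X^\epsilon/T]$. We may therefore keep only the $\bv$ with $|v_2-\tau v_1+Tx|\le X^\epsilon$. On these, $\sum|w_1'(v_1)w_2'(v_2)|^2\la T^{-3\alpha}$. The mean value theorem for exponential sums gives
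\[\int_{|\xi|\le qg}\Bigl|\sum_{\bv}w_1'(v_1)w_2'(v_2)e\Bigl(\frac{\xi(v_2-\tau v_1)}T\Bigr)\Bigr|^2d\xi\la g\cdot\frac{T^2}g\cdot T^{-3\alpha}.\]
At the $q$-adic place $B$, which includes the condition $(a,g)=1$, has period $(g,qW)$. We may therefore keep only the $\bv$ for which $v_2-\tau v_1+x$ is divisible by $g/(g,qW)\ge T/q$. These have total mass $O(T^{-\alpha})$. Fixing all but the last $\lfloor\log_qT\rfloor$ digits shows that each value of $v_2-\tau v_1$ modulo $g$ has mass $O(T^{2-2\alpha}/g)$. By Parseval's identity the sum over $a\bmod g$ corresponding to the last display is again $O(T^{2-3\alpha})$. At either place Cauchy's inequality gives $\Delta_g^2\la T^{3\delta}E_W$.

For \eqref{eq:Omega} we may suppose that $m$ is large. Fix $t$, and a class of level $W$. If $m_g\sim m$ then $L_g$ has a vector with $|\bz|_g\ll W/g$ and $0<z_1\ll W$. For each $z_1$ the class allows $O(1)$ values of $z_2$. Each occurs with conditional probability $O(W^2/gz_1)$ at the real place, and $O((z_1,T)/T)$ at the $q$-adic place. Summing over $z_1$ gives $\la W/T\asymp m^{-2}$, and both bounds follow.
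\end{proof}

For the rest of this section $E_W$ and $\Omega_g$ refer to $\mathcal P$. Put $p=17/5$ in Case I and $p=5$ in Case II.

\begin{lmm}[Moments of slices]\label{lmm:Moments}
We have $\E\,\fs_Y^p\la1$ and $\E\,\fm_Y^2\la1$. In Case I we also have
\begin{equation}\label{eq:Rec}
\fs_{YZ}\la\fs_Y+\fs_Z\max_{Y<g\le qY}\Omega_g^{1/2}.
\end{equation}
\end{lmm}
\begin{proof}
Let $\Delta_g$ now be maximized over pairs from $\mathcal P$. For $Y$ a power of $q$, Fourier inversion gives $\fs_Y\la1+\sum_{g\mid Y}\Delta_g$. (At the real place, first majorize $\mathbf 1_{[-1,1]}$ by a Schwartz function with spectrum in $[-1,1]$. Its transform is an absolutely convergent superposition of the characters $e(x\xi)$.) By Lemma \ref{lmm:Delta},
\[\E\,\Omega_g^{p/2}\la\max_{m\ge1}\ m^{\delta-1}g^{(5\delta-1)/2}\bigl(m^{3\delta}g^{(3\delta+\delta_4)/2}\bigr)^{p/2-1}.\]
The exponent of $m$ is negative. So is that of $g$, because $5\delta+(p/2-1)(3\delta+\delta_4)<1$. Indeed this quantity is $7.149\delta$ in Case I with $s\le q/5$, at most $7.8\delta$ in Case I with $\delta\le1/8$, and $9.605\delta$ in Case II. The bound for $\fm_Y$ follows from \eqref{eq:Omega}.

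In Case I let $g>1$, let $Z'$ be a power of $q$, and expand the outer block of length $Z'$ in $\Delta_{Z'g}$. As in the previous proof, these digits are confined to $\la1$ slices. For each choice of them, the remaining integral or sum is at most $Z'\Delta_g$. Thus $\Delta_{Z'g}\la\fs_{Z'}\Delta_g$. We use this with $1<g\le q$ for the levels up to $Y$, and with $Y<g\le qY$ for the others.
\end{proof}

Let $\mathcal N(N)$ be the set of integer pairs $\bn$ with $n_1\sim N$, $1/2\le n_2/n_1\le2$ and $(n_1,n_2)=(n_1n_2,q)=1$. Such a pair has a slope $\tau_{\bn}=n_2/n_1$ at each place. Put
\[C_h(\bn)=X\sum_{m\ge1}h(mn_1)\overline{h(mn_2)},\qquad\Theta(N)=(1+XN^{-1/\nu})^\delta.\]
The middle block of digits may be much longer than the end blocks. The next lemma controls its slices in terms of the slope at level $Y$ only.

\begin{lmm}[Long slices]\label{lmm:Long}
Let $1\ll N\ll X^{1/3}$ and $X=Y^2U$, where $Y$ and $U$ are powers of $q$ and $Y\gg\min(X^{1/2},N^{25/16})$. There is a set $\mathcal B\subseteq\mathcal N(N)$, and at each place a function $\fS(\tau)$, such that
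\[\sum_{\bn\in\mathcal B}C_{F_X}(\bn)\la\Theta(N)N^{0.999},\qquad\E\bigl(\fS\,\fs_Y^2\,\fm_Y^{0.21}\bigr)^{1.01}\la1,\]
and $\fs_U(\tau_{\bn})\la\Theta(N)\fS(\tau)$ whenever $\bn\notin\mathcal B$ and $\tau_{\bn},\tau$ are in the same class of level $Y$.
\end{lmm}
\begin{proof}
Write $\Theta=\Theta(N)$. If $U\ll1$ or $N\ll1$, take $\mathcal B=\emptyset$ and $\fS=1$. So assume $Y\gg N^{25/16}$. In Case II we have $U/Y^2\ll XN^{-1/\nu}$, and by \eqref{eq:Sub} we may take $\mathcal B=\emptyset$ and $\fS=\fs_Y^2$. The moment bound follows from Lemma \ref{lmm:Moments} and H\"older's inequality, since $1.01(4/5+0.105)<1$.

In Case I, let $\mathcal B$ consist of the $\bn$ for which $E_W(\tau_{\bn})>N^{0.28}W^{2\delta-1}$ for some level $W\le qN$ at one of the places. At each place the slopes with this property have measure $\la N^{-0.28}$.

If $g\asymp N^2$ then $\bn$ is a primitive vector of norm $\asymp g^{-1/2}$ in the lattice $L_g$ of slope $\tau_{\bn}$, so $m_g(\tau_{\bn})\ll1$. Hence for $N^2<g\le qN^2$ we have $\Omega_g\ll\Omega:=N^{3\delta}\sum_{N\ll W\le qN}E_W$ at $\tau_{\bn}$. Applying \eqref{eq:Rec} twice, together with \eqref{eq:Sub}, gives
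\[\fs_{X/N}(\tau_{\bn})\la\Theta\,\fs_{N^{43/7}}\la\Theta\bigl(\fs_N^2+\Omega N^{15\delta/7}\bigr).\]
The last bracket has mean $\la1+N^{50\delta/7-1}\ll1$ over all slopes.

The outer blocks of $mn_1$ and $mn_2$, of a suitable length $\asymp X/N$, determine $m$ and lie in $O(1)$ slices. By \eqref{eq:F} it follows that $C_{F_X}(\bn)\ll N^{2\delta-1}\fs_{X/N}(\tau_{\bn})$ at \emph{either} place. When $\bn$ is exceptional at one place we use this at the other. Now let $Z\asymp N$ be a power of $q$. If $\bn,\bn'$ lie in the same class of level $Z$ at both places, then $\det(\bn,\bn')$ is $O(N)$ and divisible by $Z$, which leaves $O(1)$ choices of $\bn'$. So for upper bounds we may average over the two slopes independently. This gives $\sum_{\mathcal B}C_{F_X}\la\Theta N^{1+2\delta-0.28}$, as required.

If $\bn\notin\mathcal B$ then $\Omega\ll N^{5\delta-0.72}\le1$, so \eqref{eq:Rec} gives $\fs_U\la\Theta\fs_{N^8}\la\Theta\fs_{N^2}$. Choose $Z\asymp N^{25/16}$ with $qZ\le Y$. By one more use of \eqref{eq:Rec} we may take
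\[\fS=\fs_Y+N^{7\delta/16}\max_{Z<g\le qZ}\min\bigl(\Omega_g,\ m_g^{1+\delta}g^{(5\delta-1)/2}N^{0.28}\bigr)^{1/2}.\]
By \eqref{eq:Omega}, the $(17/5)$th moment of the second term is
\[\la\max_{m\ge1}\ m^{\delta-1+0.7(1+\delta)}N^{1.4875\delta+0.196-1.328125(1-5\delta)}.\]
Both exponents are negative for $\delta\le0.1387$. Since $1.01(15/17+0.105)<1$, H\"older's inequality completes the proof.
\end{proof}

\section{The large sieve on a slice}
In this section we fix a place, a slope $\tau$ and a power $Y$ of $q$, and drop the subscript from $L_Y$, $|\cdot|_Y$, $\fs_Y$ and $\fm_Y$. Let $|G(\bv)|\le F_Y(v_1)F_Y(v_2)$. Define a function on $L$ by
\[G_\tau(\bv)=YG(\bv)\omega(v_2-\tau v_1)\quad\text{(real)},\qquad G_\tau(\bv)=YG(\bv)\quad\text{($q$-adic)},\]
where $\omega$ is a fixed smooth function with $\mathbf 1_{[-5,5]}\le\omega\le\mathbf 1_{[-6,6]}$. Then
\begin{equation}\label{eq:Norms}
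\sum|G_\tau|\ll\fs,\qquad Y\sum|G_\tau|^2\ll\fs Y^{2\delta}.
\end{equation}
We write $\hat G_\tau(\beta)=\sum_{\bv\in L}G_\tau(\bv)e(\beta\cdot\bv)$. Let $L^*$ and $|\cdot|^*$ be the dual lattice and norm, and scale Lebesgue measure $d\beta$ so that the character group $\R^2/L^*$ has measure $1$. Put $\theta=7/25$ in Case I and $\theta=1/4$ in Case II.

\begin{lmm}[Hybrid estimate]\label{lmm:Hybrid}
Let $B$ be a power of $q$. Let $b=1$ at the real place, and $b\mid q^\infty$ at the $q$-adic place. Put $H=bB$, and let $1\le D\le Y^\theta/H$. Let $\mathcal F\subset\R^2/L^*$ consist of characters of order $\sim D$, the orders being coprime to $q$ at the $q$-adic place. Suppose that
\begin{equation}\label{eq:Spread}
|\bz|\gg DY^{-2/3}\quad\text{whenever }\rho\in\mathcal F,\ 0\ne\bz\in L,\ \rho\cdot\bz\in\Z.
\end{equation}
Then, with $\rho'$ running over the characters of order dividing $b$,
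\[\mathcal T:=\frac Y{DH}\sum_{\rho\in\mathcal F}\sum_{\rho'}\int_{|\beta|^*\le B}|\hat G_\tau(\rho+\rho'+\beta)|^2d\beta\la\frac{\fs^2\fm^{0.21}}{(DH)^{1/200}}.\]
\end{lmm}
\begin{proof}
By \eqref{eq:Norms} we may assume that $DH$ is large.

\emph{Pieces and cells.} Apply Parseval's identity to the sum over $\rho'$. For the integral we follow Gallagher \cite{Gal}, and apply Plancherel's theorem to the convolution with a ball of radius $1/10B$. The balls are parallelograms, so for some tiling of the plane by such balls we obtain
\[\mathcal T\ll\frac HD\sum_P\sum_{\rho\in\mathcal F}|\hat G_P(\rho)|^2.\]
Here a \emph{piece} $P$ is the intersection of a tile with a coset of $bL$, and $G_P=\mathbf 1_PG_\tau$.

For a power $T\le Y$ of $q$, divide each piece into \emph{cells} $C$ by fixing the outer blocks $v_1',v_2'$ of length $T$. At the real place we take $T\ge B$. Differences of points in a cell lie in the unit ball of a normed lattice $(\Gamma_T,\|\cdot\|_T)$ of size $W_T$, where
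\begin{align*}
\Gamma_T&=\Z^2,&\|\bz\|_T&=B|\bz|_{BY/T},&W_T&=Y/BT&&\text{(real)},\\
\Gamma_T&=bL\cap T\Z^2,&\|\bz\|_T&=B|\bz|,&W_T&=Y(b,T)/TH^2&&\text{($q$-adic)}.
\end{align*}
As $T$ increases, $W_T$ decreases by bounded factors from $Y/H^2$ to at most $1/H$. In the second line $\Gamma_T=[b,T]L_g$ with $g=Y(b,T)/T$. So at both places $\Gamma_T$ is a rescaling of some $L_g$ with $g\mid Y$, and its first minimum is at least $1/(\fm\sqrt{W_T})$. Restriction to $\Gamma_T$ keeps the elements of $\mathcal F$ distinct and preserves their orders.

On $C$ we have $|G_\tau|\le h(C):=Y(Y/T)^{-2\alpha}F_T(v_1')F_T(v_2')$. We claim that, summing over the cells of one piece which meet the support of $G_\tau$,
\begin{equation}\label{eq:Cells}
\sum_Ch(C)\ll\fs\,W_T^{2\delta-1}H^{4\delta-2}(q^j/b)^{2\delta},
\end{equation}
where $j$ is minimal with $b\mid q^j$. At the real place the outer blocks of length $B$ take $O(1)$ values, and the rest of $\bv'$ lies in $O(1)$ slices. Hence $\sum F_T(v_1')F_T(v_2')\ll B^{-2\alpha}\fs B/T$. At the $q$-adic place, with $J=\min(T,q^j)$, there are at most $J/(b,T)$ values of $\bv'$ modulo $J$, and the same sum is $\ll J^{2\delta}\fs/(T(b,T))$. Both bounds give \eqref{eq:Cells}.

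Put $\gamma=H^{4\delta-1}(q^j/b)^{2\delta}$. In Case I we have $q^j/b\le q$, so $\gamma\ll H^{-0.4}$. In Case II we have $b\ge2^j$ and $q^{2\delta j}\le(25/16)^j\le b^{0.65}$, so $\gamma\le H^{-0.1}$.

Suppose that for some $\mathcal F'\subseteq\mathcal F$ and some $T$, every cell satisfies
\begin{equation}\label{eq:K}
\sum_{\rho\in\mathcal F'}|\hat G_C(\rho)|^2\la Kh(C)\sum|G_C|.
\end{equation}
By Cauchy's inequality over the cells with weights $h(C)$, together with \eqref{eq:Cells} and \eqref{eq:Norms}, the set $\mathcal F'$ contributes $\la\fs^2\gamma KW_T^{2\delta-1}/D$ to $\mathcal T$. We call $KW_T^{2\delta-1}/D$ the \emph{cost} of $\mathcal F'$.

\emph{Isolated characters.} Since $Y/H^2\ge D^{1/\theta}$, we may choose $T_0$ with $W_0:=W_{T_0}\asymp D^{1/\theta}$. For a rational direction, let $\bz$ be a primitive vector of $\Gamma_T$ in that direction, and put
\[\ell_T=1/\|\bz\|_T,\qquad M_T=W_T/\ell_T.\]
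A cell meets $O(1+M_T)$ consecutive lattice lines in this direction, each in $O(1+\ell_T)$ points. Both $\ell_T$ and $M_T$ are non-increasing in $T$, change by bounded factors at each step, and satisfy $\ell_T\le\fm^2M_T$. The denominator $r$ of $\rho\cdot\bz$ does not depend on $T$, and divides the order of $\rho$. Say that $\rho$ is \emph{aligned} with the direction if $rM_{T_0}\le C_0D^2$, where $C_0$ is a large constant.

Identify $\Gamma_{T_0}$ with $\Z^2$. Suppose that $\mathbf a_1/d_1\ne\mathbf a_2/d_2$ are points of $\R^2$ within dual distance $1$ which represent elements of $\mathcal F$ of orders $d_1,d_2$. Then $(d_2\mathbf a_1-d_1\mathbf a_2)^\perp$ is a non-zero lattice vector of norm $O(D^2/W_0)$ whose scalar product with each point is an integer. So both characters are aligned with its direction. The characters aligned with no direction are therefore $1$-separated, from each other and from their own translates. The two-dimensional large sieve gives \eqref{eq:K} for them with $K=W_0$, at cost
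\[D^{2\delta/\theta-1}\le D^{-0.009}.\]

\emph{Aligned characters.} Fix a direction, and let $\mathcal F'$ be the set of characters aligned with it which have $r\sim R$. Thus $R\ll D$ and $M_{T_0}\ll D^2/R$. We claim that for every $T$ we may take
\begin{equation}\label{eq:KLine}
K=(M_T+D^2/R)\,R^2(1+\ell_T/R^2)^{\alpha}.
\end{equation}
In a basis of $\Gamma_T$ beginning with $\bz$ we have $\rho=(a/r,a'/d)$ with $r\mid d$. For fixed $a/r$ the second coordinates are $\gg R/D^2$ apart. The large sieve in this coordinate gives the first factor, and leaves a sum over $a/r$ on each line separately. Cut the line into $n\ll1+\ell_T/R^2$ runs of about $R^2$ points. The large sieve on each run, followed by Cauchy's inequality, bounds this sum by
\[O(R^2)\Bigl(\sum_{\text{runs}}\max_{\text{run}}|G_C|\Bigr)\sum_{\text{line}}|G_C|.\]
For one of the two coordinates, the digits not fixed by the cell form a non-constant arithmetic progression $v''$ along the line, and $|G_C|\le h(C)(Y/T)^\alpha F_{Y/T}(v'')$. By \eqref{eq:F}, the sum of $F_{Y/T}$ over $u$-separated points in an interval of length $O(nu)$ is $\la(nT/Y)^\alpha$ for any $u\ge1$. Treating odd and even runs separately, the bracket is $\la h(C)n^\alpha$. This proves \eqref{eq:KLine}.

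For the smallest $T$, \eqref{eq:Spread} gives $M_T\gg DY^{1/3}/HR\ge D^2/R$. So there is a $T\le T_0$ with $M_T\asymp D^2/R$. It has $\ell_T\ge\ell_{T_0}\gg W_0R/D^2\gg R^2$, and with this choice the cost is
\begin{equation}\label{eq:Cost1}
\ll D^{4\delta-1}\ell_T^\delta.
\end{equation}
In Case II this is $\ll D^{6\delta-1}\fm^{2\delta}$, and there are $O(1+D^4/W_0)=O(1)$ directions with $M_{T_0}\ll D^2$. This proves the lemma in Case II.

In Case I there are more directions. Let $(z_1,z_2)$ be primitive in $\Z^2$ in the given direction. Directly from the definitions,
\[M_T=\max(x,yW_T).\]
At the real place $x=|z_1|/H$ and $y=H|z_2-\tau z_1|$; here $z_1\ne0$, since $M_{T_0}\ll D^2$ and $DH$ is large. At the $q$-adic place $x=\max|z_i|/H$ and $y=H\max|z_i|/(z_2-\tau z_1,q^\infty)$. Thus $1/H\le x\ll D^2/R$ and $y\ll D^2/W_0$.

We have $\ell_T=\min(W_T/x,1/y)$, so $\ell_T\ll x\fm^2$ for every $T$. This is immediate from $\ell_T\le\fm^2M_T$ if $W_T\le x/y$, and otherwise follows by using that inequality where $W_T\asymp x/y$. Hence \eqref{eq:Cost1} is $\ll D^{4\delta-1}(x\fm^2)^\delta$. Alternatively, choose $W_T\asymp xR^2\ll W_0$ in \eqref{eq:KLine}. Then $\ell_T\ll R^2$ and $K\ll D^2R$, and the cost is
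\begin{equation}\label{eq:Cost2}
\ll DR(xR^2)^{2\delta-1}\le Dx^{2\delta-1}.
\end{equation}

When $W_T\asymp x_0W_0/D^2$, every direction under consideration with $x\sim x_0$ has $M_T\ll x_0$. So there are $O(1+x_0D^2/W_0)$ of them. For the second term in this count we use \eqref{eq:Cost2}. For the first we use the geometric mean of \eqref{eq:Cost1} and \eqref{eq:Cost2} with weights $3/4$ and $1/4$. As $1/H\ll x_0\ll D^2$, the total cost is
\[\la D^{3+4\delta-25/7}+H^{1/4}D^{3\delta-1/2}\fm^{3\delta/2}\ll H^{1/4}D^{-0.01}\fm^{0.21}.\]
Since $\gamma\ll H^{-0.4}$, this completes the proof.
\end{proof}

For $\bn\in\mathcal N(N)$ define
\[V(G;\bn)=NY^2\sum_{|c|\le4N}\Bigl|\sum_{\bv}G(\bv)\Bigr|^2,\]
where the inner sum is over $\det(\bn,\bv)=c$ at the real place and over $\det(\bn,\bv)=Yc$ at the $q$-adic place. Let $\bar V(G;\tau)=YN^{-2}\sum V(G;\bn)$, summed over the $\bn$ whose slope is in the class of $\tau$ of level $Y$.

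\begin{lmm}[Mean square of the carries]\label{lmm:Carry}
Let $N^{3/2}\ll Y\ll N^{1.564}$ and $D_1\ge1$. Then
\[\bar V(G;\tau)\la\frac{\fs^2\fm^{0.21}}{\min(D_1,Y)^{1/1000}}+\fM,\qquad\fM=Y\sum_{\operatorname{ord}\rho<D_1}\int_{|\beta|^*\le D_1}|\hat G_\tau(\rho+\beta)|^2d\beta.\]
\end{lmm}
\begin{proof}
Put $S=Y/N\gg Y^{1/3}$. Each $\bn$ in the class lies in $L$ and has $|\bn|\asymp1/S$. So each coset of $\Z\bn$ meets the support of $G_\tau$ within $O(S)$ consecutive points. If $\omega_1$ is a smooth compactly supported function equal to $1$ on a long enough interval, then by Parseval's identity
\[V(G;\bn)\ll\frac NS\sum_{\bv\in L}\Bigl|\sum_i\omega_1(i/S)G_\tau(\bv+i\bn)\Bigr|^2\ll Y\int_{\|\bn\cdot\beta\|\le X^\epsilon/S}|\hat G_\tau(\beta)|^2d\beta,\]
the integral being over $\R^2/L^*$. Let $r(\beta)$ count the $\bn$ in the class with $\|\bn\cdot\beta\|\le X^\epsilon/S$. These give points of $L\times\Z$ in the convex body
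\[\{(\bz,j):|\bz|\ll1/S,\ |\bz\cdot\beta-j|\le X^\epsilon/S\}.\]
If the lattice points in this body span $\R^3$, then comparison with its volume gives $r(\beta)\la N^2/YS$.

Suppose they do not, and that $r(\beta)\ge2$. No two of our $\bn$ are parallel, because they are primitive. So the points span a plane $j=\rho\cdot\bz$, where $\rho$ has some finite order $d$. The $\bn$ lie in the kernel of $\rho$, which has index $d$ in $L$, and satisfy $|\bn\cdot(\beta-\rho)|\le X^\epsilon/S$. Comparison with the area gives
\[r(\beta)\la\frac{N^2}{Yd(1+|\beta-\rho|^*)}.\]
The kernel contains two independent vectors of norm $O(1/S)$. Hence all its non-zero vectors have norm $\gg dS/Y\gg dY^{-2/3}$.

In all cases, then,
\[\frac Y{N^2}r(\beta)\la\frac Y{N^2}+Y^{-\theta}+\sum_{\rho,B}\frac{\mathbf 1_{|\beta-\rho|^*\le B}}{dB},\]
where $B$ runs over powers of $q$, $dB\le Y^\theta$, and $\rho$ has the property just found. By \eqref{eq:Norms} the first two terms contribute $\la\fs Y^{-1/1000}$ to $\bar V$. The terms with $dB<D_1$ contribute $\la\fM$. To the others we apply Lemma \ref{lmm:Hybrid}. At the $q$-adic place we first split $\rho$ into parts of orders $b=(d,q^\infty)$ and $d/b$. The latter part satisfies \eqref{eq:Spread}, since $b$ times any vector in its kernel lies in the kernel of $\rho$.
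\end{proof}

\section{Bilinear sums}
We first show that subtracting the model removes the term $\fM$.

\begin{lmm}\label{lmm:Major}
Let $w$ be a block of $f$ of length $Y\ge X^{1/5}$, and put $h=w-w^\sharp$ and $D_1=D_0^{1/2}$. Let $G(\bv)=h(v_1)\overline{h(v_2)}e(\mathbf j\cdot\bv/r)$ with $\mathbf j\in\Z^2$ and $r\le D_1$. Then at each place $\E\,\fM\la D_0^{O(1)}Q^{-c}$.
\end{lmm}
\begin{proof}
The values of $\hat G_\tau$ occurring in $\fM$ have the form
\begin{gather*}
\int\hat\omega(\xi/Y-t)\,\hat h(\gamma_1-\tau\xi/Y)\,\hat{\bar h}(\gamma_2+\xi/Y)\,d\xi\qquad\text{(real)},\\
\sum_{\xi\in a_0/bY+Y^{-1}\Z/\Z}\hat h(\gamma_1-\tau\xi)\,\hat{\bar h}(\gamma_2+\xi)\qquad\text{($q$-adic)}.
\end{gather*}
Here $\gamma_i=a_i/d+t_i/Y$, $b\mid q^\infty$, and $b,d,|t|,|t_i|\le D_0$. The parameters range over a set of total measure $D_0^{O(1)}$ which does not depend on $\tau$, so we may fix them. We split the frequencies $\xi$ into levels $g$, as in the definition of $\Delta_g$. Put $Z=Q^{c_0}$, with $c_0=c_0(q)$ so small that every divisor of $q^\infty$ up to $D_0Z$ divides $Q$.

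Consider the levels $g>Z$. The function $h(v)e(\gamma_iv)$ is a combination of $O(D_0^2)$ weights with bounded coefficients. The factor $\hat\omega$ and the restriction to a coset are superpositions of characters $e(x\xi)$ of total mass $O(1)$. The levels which are not negligible divide $YY'$ for a power $Y'\la D_0^{O(1)}$ of $q$. We extend our weights to this length by appending zero digits at the inner end, at the cost of a factor $Y'^2$. Lemma \ref{lmm:Delta} gives $\E\Delta_g^2\la g^{-1/7}$, so these levels contribute $\la D_0^{O(1)}Z^{-1/7}$ in mean square.

The remaining $\xi$ have measure, or number, $O(Z^2)$. For them the argument $\vartheta$ of $\hat h$ satisfies $Q\vartheta\equiv\rho+O(D_0ZQ/Y)\pmod 1$ with $\rho\in\mathcal R$. Since $w_0$ has length $Y/Q^2$, \eqref{eq:Flat} gives
\[|\hat h(\vartheta)|\le|\hat w_0(Q\vartheta)-\widehat{w_0^\flat}(Q\vartheta)|\ll D_0^{O(1)}Z/Q.\]
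The other factor is $O(A)$, and the lemma follows.
\end{proof}

\begin{prpstn}\label{prp:TypeII}
Let $X^\nu\ll N\ll X^{1/3}$ and $a_m,b_n\la1$. Then
\[\sum_{n\sim N}\sum_ma_mb_n(f-f^\sharp)(mn)\la D_0^{-c}.\]
\end{prpstn}
\begin{proof}
\emph{Separating the ends.} For the moment let $1\ll N\ll X^{1/3}$ be arbitrary, and let $Y,U$ satisfy the hypotheses of Lemmas \ref{lmm:Long} and \ref{lmm:Carry}. Let $h=h_1\otimes h_2\otimes h_3$ with $|h_1|,|h_3|\le F_Y$ and $|h_2|\le F_U$, and suppose that $h\ge0$ or $h(0)=0$. Put $G_i(\bv)=h_i(v_1)\overline{h_i(v_2)}$. For $\bn\in\mathcal N(N)$, the point $\bv_1+Y\bv_2+YU\bv_3$ lies in $\Z\bn$ exactly when
\[\det(\bn,\bv_1)=Yc_1,\qquad\det(\bn,\bv_2)=-c_1-Uc_3,\qquad\det(\bn,\bv_3)=c_3\]
for some integers $c_1,c_3$, and then $|c_1|,|c_3|\le4N$. For fixed $c_1$ the middle equation puts $\bv_2$ in a $q$-adic slice. For fixed $c_3$ it puts $\bv_2$ in $O(1)$ real slices. So Schur's test gives
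\[N|C_h(\bn)|\ll\bigl(\fs_U(\tau_{\bn})V(G_1;\bn)\bigr)^{1/2}\bigl(\fs_U(\tau_{\bn})V(G_3;\bn)\bigr)^{1/2},\]
the first factor being $q$-adic and the second real. By Cauchy's inequality and Lemma \ref{lmm:Long},
\begin{equation}\label{eq:Ends}
\sum_{\bn\in\mathcal N(N)\setminus\mathcal B}|C_h(\bn)|\la N\Theta(N)\bigl(\E\,\fS\bar V(G_1;\tau)\bigr)^{1/2}\bigl(\E\,\fS\bar V(G_3;\tau)\bigr)^{1/2}.
\end{equation}
Both averages are $\la1$, by Lemma \ref{lmm:Long} and Lemma \ref{lmm:Carry} with $D_1=1$. Taking $Y\asymp\min(X^{1/2},N^{25/16})$, we deduce that
\begin{equation}\label{eq:Upper}
\sum_{\bn\in\mathcal N(N)}C_{F_X}(\bn)\la N\Theta(N)\qquad(1\ll N\ll X^{1/3}).
\end{equation}

\emph{Replacing the end blocks.} Now let $N$ be as in the statement, and let $Y$ be the largest power of $q$ up to $\min(X^{1/2},N^{25/16})$. Then $Y\gg N^{3/2}\gg X^{0.21}$. Write $f=f_1\otimes f_2\otimes f_3$ with lengths $Y,U,Y$, and let $h$ be either of
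\[(f_1-f_1^\sharp)\otimes f_2\otimes f_3,\qquad f_1^\sharp\otimes f_2\otimes(f_3-f_3^\sharp).\]
Then $h\ll A^2F_X$, and $h$ is supported on integers coprime to $q$. By Cauchy's inequality,
\[\Bigl|\sum_{n\sim N}\sum_ma_mb_nh(mn)\Bigr|^2\la\frac1N\sum_{r<2N}\sum_{\bn\in\mathcal N(N/r)}|C_h(r\bn)|.\]
We have $\Theta(N/r)\ll r^{\delta/\nu}\le r^{0.995}$. Put $R_0=D_0^{10^{-4}}$. For $r\sim R\ge R_0$ we merge $r$ with the variable $m$, and use the divisor bound and \eqref{eq:Upper}. These terms contribute $\la A^4R_0^{-1/200}\le D_0^{-c}$.

For $r<R_0$ we use $\mathbf 1_{r\mid m}=r^{-2}\sum_{\mathbf j\bmod r}e(m\,\mathbf j\cdot\bn/r)$. This writes $C_h(r\bn)$ as an average of sums $C_h(\bn)$ in which each $G_i$ is twisted by a character modulo $r$. The proof of \eqref{eq:Ends} applies to these, with $N/r$ in place of $N$ and the same $Y$. At the end where the model is subtracted we take $D_1=D_0^{1/2}$ in Lemma \ref{lmm:Carry}. Trivially $\fM\ll D_0^{O(1)}\fs_Y^2$, so Lemmas \ref{lmm:Long} and \ref{lmm:Major} give
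\[\E\,\fS\fM\le(\E\,\fM)^{1/101}(\E\,\fS^{1.01}\fM)^{100/101}\la D_0^{O(1)}Q^{-c}\le D_0^{-1}.\]
The pairs in $\mathcal B$ are covered by Lemma \ref{lmm:Long}. So the terms with $r<R_0$ contribute $\la A^4R_0D_1^{-1/2000}\le D_0^{-c}$. We may therefore replace $f$ by $f_1^\sharp\otimes f_2\otimes f_3^\sharp$.

\emph{Replacing the middle block.} Write $f_0=f_a\otimes f_b\otimes f_c$, with lengths $Y_0=Y/Q^2$, $U_0=UQ^2$ and $Y_0$. It remains to compare $f_0^\flat$ with
\[(f_a^\flat\otimes f_b\otimes f_c^\flat)(n_0)=\frac{Q^2}X\sum_{\rho,\rho'\in\mathcal R}\hat f_a(\rho)\hat f_c(\rho')e(-\rho n_0)\,u(\lfloor n_0/Y_0\rfloor),\]
where $u(y)=U_0f_b(y\bmod U_0)e(\rho Y_0y-\rho'\lfloor y/U_0\rfloor)$. The function $u$ has a period $P\le U_0D_0^2$ and mean square at most $U_0^\delta$. Its mean is $\hat f_b(Y_0\rho)$ if $\rho'=Y_0U_0\rho$, and $0$ otherwise. So replacing $u$ by its mean gives exactly $f_0^\flat$.

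To bound the difference, fix $\rho,\rho'$ and the blocks $n_\pm$ of $mn$. Split $m$ and $n$ into residue classes modulo $Q$ times the denominator of $\rho$, and remove the condition that $mn$ lies in a given interval by Perron's formula. Up to a factor $Q^{O(1)}$ we are left with
\[\Sigma=\frac1X\sum_{m\le X/N}\sum_{n\sim N}a_m'b_n'\,\tilde u(\lfloor mn/Y_1\rfloor),\qquad Y_1=Y/Q,\]
where $a'_m,b'_n\la1$ and $\tilde u$ is a translate of $u$ minus its mean. Expand
\[\tilde u(\lfloor t/Y_1\rfloor)=\sum_{0<|j|\le PY_1/2}c_je(jt/PY_1),\qquad\sum_{|j|\sim J}|c_j|^2\ll U_0^\delta\min(1,P/J).\]
We have $Y_1\ge N$ and $PY_1\le X/N$. For $|j|\sim J$, each residue modulo $PY_1$ has $\la1+J/P$ representations as $jn$. Cauchy's inequality in $m$ and orthogonality therefore give $\Sigma^2\la U_0^\delta/N$. Since $U\ll X/N^3$, this is $\ll Q^2X^{-1/20}$, which suffices.
\end{proof}

\section{Linear sums and divisor sums}
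\begin{lmm}\label{lmm:TypeI}
We have
\[\sum_{\ell\le X^{1/3}}\sum_{I\in\mathcal I}\Bigl|\sum_{\ell m\in I}(f-f^\sharp)(\ell m)\Bigr|\la D_0^{-1/2}.\]
\end{lmm}
\begin{proof}
Only $\ell$ coprime to $q$ contribute. For fixed $n_\pm$, the condition $\ell\mid n$ puts $n_0$ in a residue class modulo $\ell$. Detect this by additive characters. By \eqref{eq:Flat} the fractions in $\mathcal R$ cancel, with a total error $O(X^{-1/4})$. By Lemma \ref{lmm:Rational}(1), the fractions with denominator $\sim D$ contribute $\la D^{2\delta-1}+D(X/Q^2)^{-\alpha/2}$. Here $D_0\ll D\le X^{1/3}$, and the result follows.
\end{proof}

Let $d(m)$ be the divisor function, $c_r(m)$ the Ramanujan sum and $\gamma_0$ Euler's constant. Put $R=X^{0.14}$ and
\[\mathcal L_r(x)=\log(x/r^2)+2\gamma_0,\qquad d^\sharp(m)=\sum_{r\le R}\frac{c_r(m)}r\mathcal L_r(m),\qquad\lambda=d-d^\sharp.\]
Since $c_r(m)=\sum_{t\mid(r,m)}t\mu(r/t)$, we have
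\begin{equation}\label{eq:dSharp}
d^\sharp(m)=\sum_{t\mid m,\ t\le R}(a_t\log m+b_t)\quad\text{with }a_t,b_t\la1.
\end{equation}
Let $P\asymp X^{0.72}$ be a power of $q$, and put $H=X/P$ and $H_1=X^{0.281}$.

\begin{lmm}\label{lmm:Shifted}
Let $1\le L\ll X^\nu$ and $X'=X/L$. For $1\le h\le H/L$ let $\psi_h$ be smooth and supported on $[X'/2q,X']$, with $\psi_h^{(j)}\ll_j(H_1/X')^j$. Put $\|\psi\|^2=X'^{-1}\int|\psi|^2$. Then
\[\sum_h\sum_m\lambda(m)\lambda(m+Ph)\psi_h(m)\la\frac{X^{0.72+\nu}}L\Bigl(\frac HL\sum_h\|\psi_h\|^2\Bigr)^{1/2}.\]
\end{lmm}
\begin{proof}
We may take $\psi_h$ real. Put $n=Ph\le X'$ and
\[M_r=\frac{c_r(n)}{r^2}\int\mathcal L_r(x)\mathcal L_r(x+n)\psi_h(x)\,dx.\]
Motohashi's formula \cite[Theorem 3]{Mot1}, with its main term written in terms of Ramanujan sums, states that
\[\sum_md(m)d(m+n)\psi_h(m)=\sum_{r\ge1}M_r+\mathcal E_h,\]
where $n^{-1/2}\mathcal E_h$ is a linear combination, with absolute coefficients, of
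\begin{gather*}
\sum_j\alpha_jH_j(\tfrac12)^2t_j(n)\Phi(\kappa_j),\qquad\int_{\R}\frac{\sigma_{2it}(n)|\zeta(\frac12+it)|^4}{n^{it}|\zeta(1+2it)|^2}\Phi(t)\,dt,\\
\sum_{l\ge6}\sum_j(-1)^l\alpha_{j,l}H_{j,l}(\tfrac12)^2t_{j,l}(n)\Xi(l-\tfrac12).
\end{gather*}
Here $\kappa_j,\alpha_j,t_j,H_j$ are the spectral parameters, harmonic weights, Hecke eigenvalues and $L$-functions of the Maass cusp forms for $\mathrm{SL}_2(\Z)$. The last sum is the analogue for holomorphic forms of weight $2l$. Also $\Phi(t)=\operatorname{Re}\bigl((1+i/\sinh\pi t)\Xi(it)\bigr)$, and
\[\Xi(z)=\frac{\Gamma(\frac12+z)^2}{\Gamma(1+2z)}\int_0^\infty\psi_h(nx)\,x^{-1/2-z}\,{}_2F_1(\tfrac12+z,\tfrac12+z;1+2z;-1/x)\,dx.\]

We first show that the main terms cancel. For $(a,r)=1$, Estermann's function $\sum d(m)e(am/r)m^{-z}$ has the same polar part as $r^{1-2z}\zeta(z)^2$. By its functional equation it is $O((r(1+|z|))^{1+2\epsilon})$ on $\operatorname{Re}z=-\epsilon$. The Mellin transform of $\psi_h$ times a smooth logarithmic factor is negligible above height $X^\epsilon H_1$. Shifting the contour and using Plancherel's theorem, each of the two sums containing one $d$ and one $d^\sharp$ is
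\[\sum_{r\le R}M_r+O(X^\epsilon R^2H_1^{3/2}\|\psi_h\|).\]
The sum with two factors $d^\sharp$ equals $\sum_{r\le R}M_r$ by Poisson summation, since $R^2H_1<X'X^{-1/4}$. Also $\sum_{r>R}|M_r|\la X'\|\psi_h\|/R$, since $|c_r(n)|\le(r,n)$. As $R^2H_1^{3/2}+X'/R\ll X^{0.72+\nu}/L$, it remains to bound $\sum_h\mathcal E_h$.

The kernel in $\Xi$ is twice the Legendre function $Q_{z-1/2}(\cosh u)$, where $\cosh u=1+2x$. It therefore equals
\[\sum_{a\ge0}\gamma_a(z)e^{-(z+2a+1/2)u},\qquad\gamma_a(z)=\frac{2\sqrt\pi}{4^a}\binom{2a}a\frac{\Gamma(z+a+\frac12)}{\Gamma(z+a+1)}\ll\frac1{(1+|z|)^{1/2}}\]
for $\operatorname{Re}z\ge0$. On the support of $\psi_h(nx)$ we have $e^u\asymp X'/n$ and $u\gg1$. Hence
\[n^{1/2}\Xi(z)=X'^{1/2}\sum_{a\ge0}\gamma_a(z)\int\Psi_{h,a}(u)e^{-zu}du.\]
Here $\Psi_{h,a}$ is supported on an interval of bounded length in $1\ll u\ll\log X$, has $L^2$ norm $O(e^{-ca}\|\psi_h\|)$, and has negligible Fourier transform beyond $X^\epsilon H_1$. It is enough to treat a single $a$, which we omit from the notation. Put $\hat\Psi_h(t)=\int\Psi_h(u)e^{-itu}du$ and $\Sigma=\sum_h\|\psi_h\|^2$.

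The holomorphic terms decay exponentially in $l$, and by Deligne's bound they contribute $\la X'^{1/2}\|\psi_h\|$. By the fourth moment of $\zeta$ the integral contributes $\la(X'H_1)^{1/2}\|\psi_h\|$; there is no pole at $t=0$ because $\Xi(0)$ is real. After summing over $h$, both are $\la X'^{1/2}H_1\Sigma^{1/2}$.

For the Maass forms we use the Kim--Sarnak bound $t_j(n)\ll n^{7/64+\epsilon}$ \cite{Kim}, the fourth moment \cite[Theorem 3.4]{Mot2}, and the spectral large sieve in short intervals \cite{Jut}. The last two state that
\[\sum_{\kappa_j\le K}\alpha_jH_j(\tfrac12)^4\la K^2,\qquad\sum_{K\le\kappa_j\le K+1}\alpha_j\Bigl|\sum_{h\le H}x_ht_j(h)\Bigr|^2\la(K+H)\sum_h|x_h|^2.\]
By the Hecke relations $t_j(Ph)=\sum_{b\mid(q,h)}\mu(b)t_j(P/b)t_j(h/b)$. For each $b$, Sobolev's inequality on unit intervals, the large sieve and Plancherel's theorem give
\[\sum_{\kappa_j\sim K}\alpha_j\Bigl|\sum_{b\mid h}t_j(h/b)\hat\Psi_h(\kappa_j)\Bigr|^2\la(K+H)\sum_h\int\bigl(|\hat\Psi_h|^2+|\hat\Psi_h'|^2\bigr)\la(K+H)\Sigma.\]
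By Cauchy's inequality, the forms with $\kappa_j\sim K\la H_1$ contribute
\[\la X'^{1/2}P^{7/64}K^{1/2}(K+H)^{1/2}\Sigma^{1/2}\la X^{0.85975}L^{-1/2}\Sigma^{1/2}.\]
The bound in the statement is $\gg X^{0.86}L^{-1/2}\Sigma^{1/2}$, so the proof is complete.
\end{proof}

\begin{prpstn}\label{prp:Divisor}
For $1\le L\ll X^\nu$ we have
\[\sum_{\ell\sim L}\sum_{I\in\mathcal I}\Bigl|\sum_{\ell m\in I}d(m)(f-f^\sharp)(\ell m)\Bigr|\la D_0^{-1/2}.\]
\end{prpstn}
\begin{proof}
For fixed $\ell$ and $I$, $\log m$ is constant up to $O(1/Q)$. So \eqref{eq:dSharp} and Lemma \ref{lmm:TypeI} give the bound with $d^\sharp$ in place of $d$. As $\eta$ is small, it now suffices to prove
\[\sum_{\ell\sim L}\Bigl|\sum_m\lambda(m)w(\ell m)\Bigr|\la X^{-1/2000}\]
for each weight $w$ of length $X$ supported on integers $n\ge X/q$ coprime to $q$. We may assume $(\ell,q)=1$.

Write $w=w_1\otimes w_2$ with lengths $P$ and $H$. Let $\omega_2$ be a smooth cutoff supported on $[0,1]$, equal to $1$ except within $X^{-0.001}$ of the endpoints. We replace $w_2(\lfloor\ell m/P\rfloor)$ by
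\[\psi(m)=\sum_vw_2(v)\omega_2(\ell m/P-v).\]
This affects only integers $\ell m$ within $PX^{-0.001}$ of a multiple of $P$, and the error is $\la X^{-0.001\alpha}$. Since $\sum|w_1|^2\le P^{-\alpha}$, Cauchy's inequality bounds the square of what remains by
\[LP^{-\alpha}\sum_{\ell\sim L}\sum_{|h|\le H/L}\sum_m\lambda(m)\lambda(m+Ph)\psi_h(m),\qquad\psi_h(x)=\psi(x)\overline{\psi(x+Ph)}.\]
The terms with $h=0$ contribute $\la LP^{1-\alpha}H^{-\alpha}\ll X^{\delta+\nu-0.28}$. For the others we may take $h>0$ by symmetry. By the divisor bound,
\[\sum_{\ell\sim L}\sum_{h>0}\|\psi_h\|^2\ll\frac1H\sum_{\ell,h,v}|w_2(v)w_2(v+\ell h)|^2\la H^{-1-2\alpha}.\]
So by Lemma \ref{lmm:Shifted} and Cauchy's inequality they also contribute $\la X^{\delta+\nu-0.28}$. In both cases $\delta+\nu\le0.2787$, and the result follows.
\end{proof}

\section{Major arcs}
\begin{lmm}\label{lmm:Model}
We have
\[\sum_n\Lambda(n)f^\sharp(n)=\frac q{\phi(q)}\sum_nf(n)+O\bigl(\exp(-k^{2/9})\bigr).\]
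\end{lmm}
\begin{proof}
The left hand side is
\[\sum_{n_-,n_+}f_-(n_-)f_+(n_+)\sum_{\rho\in\mathcal R}\hat f_0(\rho)S(\rho),\qquad S(\rho)=\frac{Q^2}X\sum_{\substack{n\in I\\n\equiv n_-\Mod Q}}\Lambda(n)e(-\rho n_0),\]
where $I\in\mathcal I$ corresponds to $n_+$. If $\rho$ has denominator $d$, then $e(-\rho n_0)$ is a constant multiple of $e(an/d)$ with $(a,d)=1$. Expand this and the congruence in Dirichlet characters modulo $dQ$. The coefficients are at most $d^{1/2}/\phi(dQ)$. Put
\[Z_d=\sum_{\chi\bmod dQ}\ \sum_{|\gamma|\le Q^4}X^{\beta-1},\]
where $\beta+i\gamma$ runs over the non-trivial zeros of $L(z,\chi)$. The explicit formula gives
\[S(0)=\frac q{\phi(q)}+O(Z_1+1/Q),\qquad S(\rho)\ll\frac{d^{1/2}}{\phi(d)}(1+Z_d).\]
The number of these zeros with $\beta\ge\sigma$ is $O((dQ^5)^{3(1-\sigma)}k^{14})$ by \cite[Theorem 12.1]{Mon}, so $Z_d\ll k^{15}$. For $d=1$, Iwaniec \cite[Theorem 2]{Iwa} gives $1-\beta\gg(k\log k)^{-3/4}$, except possibly for one real zero of a real character. Real characters modulo $Q$ have conductor $O(1)$, so there is no exception for large $k$. Hence $Z_1\ll\exp(-k^{2/9})$, and $\rho=0$ gives the main term.

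By Lemma \ref{lmm:Rational}(2), the $\rho$ with $d\sim D\ge2$ contribute
\[\ll k^{16}D^{2\delta-1/2}\exp(-ck/\log D).\]
Summing over dyadic $D$ gives $O(\exp(-ck^{1/2}))$.
\end{proof}

\section{Proof of Theorems \ref{thrm:Main} and \ref{thrm:Sparse}}
We first show that
\begin{equation}\label{eq:Compare}
\sum_n\Lambda(n)(f-f^\sharp)(n)\la D_0^{-c}.
\end{equation}
Let $\mu_0$ be the M\"obius function restricted to $[1,X^{1/8}]$. Heath-Brown's identity \cite{HB} states that on $[1,X]$
\[\Lambda=\sum_{j=1}^8(-1)^{j-1}\binom8j\mu_0^{*j}*1^{*(j-1)}*\log.\]
Call a variable in these convolutions \emph{large} if it exceeds $X^\nu$, and split the other variables into dyadic ranges. Large variables carry the coefficient $1$ or $\log$.

If there are at least three large variables, we split these dyadically too. The smallest range then has $X^\nu\ll N\ll X^{1/3}$, and Proposition \ref{prp:TypeII} applies. If the product of the ranges of the small variables exceeds $X^\nu$, then some subproduct has size $X^\nu\ll N\ll X^{2\nu}$. Since $2\nu<1/3$, Proposition \ref{prp:TypeII} applies again.

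Otherwise the small variables have product $O(X^\nu)$, and there are at most two large ones. Write each sum over a large variable as an unrestricted sum minus a sum up to $X^\nu$. The resulting terms are of three kinds.
\begin{itemize}
\item Terms with no unrestricted variable vanish, because $3\nu<1$.
\item Terms with one are linear sums with modulus $O(X^{2\nu})$ and coefficient $1$ or $\log m$.
\item Terms with two have modulus $O(X^\nu)$ and coefficient $d(m)$ or $(1*\log)(m)=\frac12d(m)\log m$.
\end{itemize}
On each $I\in\mathcal I$ we may replace $\log m$ by a constant depending on the modulus, with a total error $\la A/Q$. Lemma \ref{lmm:TypeI} and Proposition \ref{prp:Divisor} now give \eqref{eq:Compare}.

Combining \eqref{eq:Compare} with Lemma \ref{lmm:Model}, we obtain
\[\sum_{\substack{n\in\mathcal A_k,\ n\ge q^{k-1}\\(n,q)=1}}\Bigl(\Lambda(n)-\frac q{\phi(q)}\Bigr)\ll(q-s)^k\exp(-k^{2/9}).\]
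If $0\notin\mathcal D$ then the condition $n\ge q^{k-1}$ is automatic. If $0\in\mathcal D$ we remove it by summing over all shorter lengths. The prime powers not coprime to $q$ contribute $O(k)$. Finally, $\mathcal A_k$ has $(\phi(q)-s')(q-s)^{k-1}$ elements coprime to $q$. This proves both theorems.\qed

\end{document}
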